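\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\na}{\nabla}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[A sharp strong maximum principle]{A sharp strong maximum principle for minimal hypersurfaces in spaces of Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
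We study minimal hypersurfaces in $\RCD(K,N)$ spaces, understood as closed sets whose distance functions satisfy the Laplacian comparison. We prove that two of them are either disjoint or meet in a set of positive codimension two Hausdorff measure, and that a closed set which is null for this measure cannot disconnect one of them. Both statements are sharp. They apply to limits of stationary varifolds in Ricci limit spaces, with no volume bound, non-collapsing or cone assumption, and they contain Ding's Frankel property for cross sections of limit cones. The proof also gives an interior gradient estimate for minimal graphs under a lower Ricci bound alone.
\end{abstract}

\maketitle

\section{Introduction}

Consider relatively compact geodesic balls $B_{R_i}(p_i)$, $R_i\to\infty$, in $(n+1)$-dimensional manifolds with $\mathrm{Ric}\ge-n\kappa^2$. Suppose that they converge, with their renormalized volume measures, to a pointed metric measure space $Z$. Let $M_i\ni p_i$ be the support of a stationary rectifiable $n$-varifold in $B_{R_i}(p_i)$. Along a subsequence, the $M_i$ converge locally in the Hausdorff sense to a closed set $M_\infty\subset Z$. We ask which closed sets can disconnect $M_\infty$, and how small the intersection of two such limits can be.

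Ding \cite[Theorem 1.2]{D1} treated the following case. The sequence is non-collapsing with almost nonnegative Ricci curvature, the limits are metric cones $Z=CX\times\R^{n-k}$ and $M_\infty=CY\times\R^{n-k}$ with $2\le k\le n$, and
\begin{equation}\label{vol}
\sup_i\ \cH^n(M_i\cap B_2(p_i))\big/\cH^{n+1}(B_2(p_i))<\infty .
\end{equation}
He proved that $Y$ is connected. Equivalently, $M_\infty$ stays connected when the spine $\{o\}\times\R^{n-k}$, of dimension at most $n-2$, is removed. His argument is a version of Frankel's \cite{F} on the cross section $X$. Frankel's theorem was also extended to positively curved $\RCD$ spaces by Mondino--Semola \cite{MS} and Ketterer \cite{Ke}. These results produce a point of intersection, but do not bound the size of the intersection.

In a smooth manifold the optimal result is known. Improving on Ilmanen \cite{I}, Wickramasekera \cite[Theorem 19.1]{W1}, \cite{W2} showed that the supports of two stationary integral $n$-varifolds are disjoint if their intersection is $\cH^{n-1}$-null. His proof rests on the regularity theory of stable hypersurfaces, which is not available under a lower Ricci bound. We prove the optimal result in every $\RCD(K,N)$ space $(Z,d,\m)$ with $N<\infty$.

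The \emph{codimension two Hausdorff measure} of $S\subset Z$ is
$$\cH^{-2}(S)=\lim_{\delta\to0}\ \inf\Big\{\sum_i r_i^{-2}\m(B_{r_i}(x_i)):\ S\subset\bigcup_iB_{r_i}(x_i),\ r_i<\delta\Big\}.$$
In the non-collapsed case $\m=\cH^N$ it has the same null sets as $\cH^{N-2}$. Write $\rho_M$ for the distance function from a set $M$. A relatively closed subset $M$ of an open set $U\subset Z$ will be called \emph{weakly minimal in $U$} if for each $x\in M$ there are a ball $B_r(x)\subset U$ and a constant $C$ such that
\begin{equation}\label{wm}
\Delta\rho_M\le C\rho_M\qquad\text{on }B_r(x)\setminus M
\end{equation}
in the distribution sense. Examples are the limits $M_\infty$ above (see \S6), boundaries of local perimeter minimizers \cite{MS,GMS}, and complements of open sets that are mean convex in the sense of \cite{Ke}.

\begin{theorem}\label{main}
Let $U$ be an open set in an $\RCD(K,N)$ space, $N<\infty$, and let $S\subset U$ be relatively closed with $\cH^{-2}(S)=0$. If $M_1,M_2$ are disjoint and weakly minimal in $U\setminus S$, then $\overline{M_1}\cap\overline{M_2}\cap U=\emptyset$.
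\end{theorem}

Nothing is assumed about $M_1,M_2$ along $S$. The theorem answers both questions.

\begin{theorem}\label{smp}
Let $U$ be an open set in an $\RCD(K,N)$ space, $N<\infty$.
\begin{itemize}
\item[(i)] If $M_1,M_2$ are weakly minimal in $U$, then $\cH^{-2}(M_1\cap M_2\cap B_r(x))>0$ for all $x\in M_1\cap M_2$ and $r>0$.
\item[(ii)] If $M$ is connected and weakly minimal in $U$, then $M\setminus S$ is connected for every relatively closed $S\subset U$ with $\cH^{-2}(S)=0$.
\end{itemize}
\end{theorem}

Two crossing hyperplanes in $\R^N$ meet in a set of locally finite $\cH^{N-2}$ measure, and this set disconnects each of them. So both theorems are sharp. In the setting of \cite{D1} we obtain the following result, in which $S'=\emptyset$ gives Ding's theorem without \eqref{vol}.

\begin{corollary}\label{cone}
Theorem \ref{smp} applies to all limits $M_\infty$ as in the first paragraph. In particular, suppose that the sequence is non-collapsing, $Z=CX\times\R^{n-k}$ and $M_\infty=CY\times\R^{n-k}$ with $2\le k\le n$. Then $Y\setminus S'$ is connected for every closed $S'\subset X$ with $\cH^{k-2}(S')=0$. Any two such cross sections satisfy $\cH^{k-2}(Y_1\cap Y_2)>0$.
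\end{corollary}

Ilmanen's method is to insert a stable hypersurface between the two given ones and to study a positive Jacobi field. We insert instead a nearly minimal \emph{graph} in $Z\times\R$, which is low over $M_1$ and high over $M_2$. It suffices to bound its slope near $S$, that is, to bound from below the vertical component $\Theta$ of its normal. There are two ingredients. First, $\Theta$ times the area measure of the graph is $\m$. Hence the error made by cutting off $S$ is controlled by the $L^1(\m)$ norms of the derivatives of the cut-off function up to second order, and these are small when $\cH^{-2}(S)=0$. Second, subsolutions on the graph obey a local maximum principle in terms of the capacity of $Z$ (Proposition \ref{lmp}). This replaces the monotonicity formula.

We prove that principle by applying the Bochner inequality to the solution of an obstacle problem in $Z$. The use of an ambient Bochner formula to study functions on a minimal hypersurface goes back to Choi--Wang \cite{CW}. Deng \cite{De} recently combined it with a different obstacle problem to prove an $L^2$ Michael--Simon inequality under nonnegative Ricci curvature and Euclidean volume growth. Our principle needs no lower volume bound, and it has one more consequence.

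\begin{theorem}\label{grad}
Let $\Sigma$ be a complete $n$-dimensional manifold with $\mathrm{Ric}\ge-R^{-2}$, and let $u\ge0$ be a smooth solution of the minimal hypersurface equation on $B_{6R}(p)\subset\Sigma$. Then
$$|\na u|(p)\le\exp\big(C_n(1+u(p)^2/R^2)\big).$$
\end{theorem}

Letting $R\to\infty$, we see that if $\mathrm{Ric}\ge0$, then an entire solution whose negative part grows at most linearly has bounded gradient. For the Euclidean case see \cite{BDM,Ko}. The earlier results known to us for such solutions need a lower volume bound \cite{D2}, a further curvature bound \cite{CGMR}, or small linear growth \cite{D3}.

After recalling the calculus on $\RCD$ spaces in \S2, we construct graphs of prescribed mean curvature in \S3. The local maximum principle and Theorem \ref{grad} are proved in \S4, and Theorem \ref{main} in \S5. In \S6 we deduce Theorem \ref{smp} and Corollary \ref{cone}.

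\section{Preliminary}

Let $(Z,d,\m)$ be an $\RCD(K,N)$ space with $\mathrm{spt}\,\m=Z$. Increasing $N$ and multiplying $d$ by a large constant, we assume $N\ge2$ and $K=-1$. We write $W^{1,2}=W^{1,2}(Z)$, with norm $\|u\|^2=\int(|\na u|^2+u^2)$, and $D(\Delta)=\{u\in W^{1,2}:\Delta u\in L^2\}$. We use the following known facts.

\begin{itemize}
\item[(a)] $Z$ is proper and geodesic, and satisfies the Bishop--Gromov inequality and a local $(1,1)$-Poincar\'e inequality \cite{R}. Hence, by \cite{HK}, if $\m(B_1(p))=1$ and $u\in W^{1,2}$ vanishes outside $B_5(p)$, then
\begin{equation}\label{sob}
\|u\|_{L^{N/(N-1)}}\le C_N\int(|\na u|+|u|).
\end{equation}
\item[(b)] The gradient of $u\in W^{1,2}$ vanishes a.e.\ on each level set of $u$. If $|\na u|\le L$ a.e., then $u$ has an $L$-Lipschitz representative \cite{AGS}. If $u\in D(\Delta)$ and $u,\Delta u\in L^\infty$, then $u$ is Lipschitz \cite{AMS}.
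\item[(c)] Outside a nonempty closed set $E$ we have $|\na\rho_E|=1$ a.e., and $\Delta\rho_E\le C_N(1+1/\rho_E)$ in the distribution sense \cite{G1,CM}.
\item[(d)] For $r\le1$ there is a Lipschitz $\eta\in D(\Delta)$ with $0\le\eta\le1$, $\eta=1$ on $B_r(x)$, $\eta=0$ outside $B_{2r}(x)$, and $r|\na\eta|+r^2|\Delta\eta|\le C_N$ \cite[Lemma 3.1]{MN}.
\item[(e)] By \cite[\S3.3]{G2}, each $u\in D(\Delta)$ has a symmetric Hessian, with $|\na u|\in W^{1,2}$, $|\na u|\na|\na u|=\Hess u\,\na u$ and
\begin{equation}\label{cz}
\int|\Hess u|^2\le\int\big((\Delta u)^2+|\na u|^2\big).
\end{equation}
The test functions (bounded Lipschitz $u\in D(\Delta)$ with $\Delta u\in W^{1,2}$) are dense in $D(\Delta)$. They satisfy $\frac12\Delta|\na u|^2\ge|\Hess u|^2+\ip{\na u}{\na\Delta u}-|\na u|^2$ in the sense of measures.
\end{itemize}
We never use the identity $\Delta u=\mathrm{tr}\Hess u$, which can fail in collapsed spaces.

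\begin{lemma}\label{boch}
Let $u\in D(\Delta)$ and $J_u=\Delta u\,\na u-\Hess u\,\na u$. Then
\begin{equation}\label{B}
\int\phi\big(|\Hess u|^2-(\Delta u)^2-|\na u|^2\big)\le\int\ip{\na\phi}{J_u}
\end{equation}
for $\phi\ge0$ in each of the following cases:
\begin{itemize}
\item[(1)] $u$ is Lipschitz and $\phi\in W^{1,2}\cap L^\infty$;
\item[(2)] $\phi=\gamma(|\na u|^2)$, where $\gamma$ is smooth on $[0,\infty)$ and eventually constant.
\end{itemize}
\end{lemma}
\begin{proof}
For a test function $u$ and a Lipschitz $\phi$ of bounded support, \eqref{B} follows from (e) by integration by parts. By density it holds for all $u\in D(\Delta)$ and such $\phi$. If $u$ is Lipschitz, then $J_u\in L^1\cap L^2$, so \eqref{B} extends to all nonnegative $\phi\in\R+(W^{1,2}\cap L^\infty)$. This proves (1), and (2) for test functions. In case (2),
$$\ip{\na\phi}{J_u}=2\gamma'(|\na u|^2)\big(\Delta u\Hess u(\na u,\na u)-|\Hess u\,\na u|^2\big).$$
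This is a quadratic form in $(\Delta u,\Hess u)$ whose coefficients are bounded continuous functions of $\na u$. By \eqref{cz}, both sides of \eqref{B} pass to the limit along test functions converging to $u$ in $D(\Delta)$.
\end{proof}

For a Borel set $E$ put $\capa(E)=\inf\{\|u\|^2:\ u\ge0,\ u\ge1\text{ a.e.\ on }E\}$, so that $\m(E)\le\capa(E)$.

\begin{lemma}\label{null}
Let $S_0$ be compact with $\cH^{-2}(S_0)=0$, and let $\sigma>0$. There is a nonnegative Lipschitz $\eta\in D(\Delta)$ such that $\eta\ge1$ near $S_0$, $\eta=0$ outside $B_\sigma(S_0)$, and
\begin{equation}\label{small}
[\eta]:=\int\big(\eta+|\na\eta|+|\Delta\eta|+|\Hess\eta|\big)\le\sigma .
\end{equation}
Moreover $\|\min\{\eta,1\}\|^2\le\sigma$. In particular, $\m(S_0)=0$ and $S_0$ has open neighborhoods of arbitrarily small capacity.
\end{lemma}
\begin{proof}
Cover $S_0$ by finitely many balls $B_{r_i}(x_i)$ meeting $S_0$, with $r_i<\min\{1,\sigma/3\}$ and $\sum r_i^{-2}\m(B_{r_i}(x_i))$ small. Let $\eta_i$ be the functions from (d). By \eqref{cz}, the Cauchy inequality and volume doubling, $[\eta_i]\le C_Nr_i^{-2}\m(B_{r_i}(x_i))$. So $\eta=\sum\eta_i$ satisfies \eqref{small}. For $\xi=\min\{\eta,1\}$ we have $\xi^2\le\eta$ and $\int|\na\xi|^2=-\int\xi\Delta\eta$, which gives $\|\xi\|^2\le[\eta]$.
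\end{proof}

\noindent\textbf{Conventions.} Integrals are taken with respect to $\m$, and relations between measurable functions or sets are understood a.e. We write $B_r(E)=\{\rho_E<r\}$, $u_+=\max\{u,0\}$, and $B_r=B_r(p)$ once $p$ is fixed. In \S4, $C$ denotes constants depending only on $N$.

\section{Graphs of prescribed mean curvature}

Call $a:[0,\infty)\to(0,1]$ \emph{admissible} if $a(s)$ is a smooth function of $s^2$, nonincreasing and eventually constant, and $(sa(s))'\ge a_0$ for some $a_0>0$. For every $L$ there is an admissible $a$ equal to $(1+s^2)^{-1/2}$ on $[0,L]$. Indeed, take $a(s)=\exp(-\int_0^s\xi(t)\frac{t}{1+t^2}dt)$, where $0\le\xi\le1$ is smooth, compactly supported, and equal to $1$ on $[0,L]$.

For $u\in D(\Delta)$ put $H=\Hess u$, $s=|\na u|$ and $e=\na u/s$, with $e=0$ where $s=0$. Put
$$V=a(s)\na u,\qquad \theta=-sa'(s)/a(s)\in[0,1),\qquad A=I-\theta\,e\otimes e .$$
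Then $f:=\dv V=a(\Delta u-\theta H(e,e))\in L^2$.

\begin{lemma}\label{wb}
We have
\begin{equation}\label{w22}
a_0\int|H|^2\le\int (f\Delta u+s^2),\qquad a_0\int(\Delta u)^2\le\int (f\Delta u+|H||\Delta u|).
\end{equation}
If $f\in W^{1,2}$ and $u,\phi$ are as in Lemma \ref{boch}, then
\begin{equation}\label{jac0}
\int a^2s\ip{A\na s}{\na\phi}\le\int\phi\big(|V|^2-\ip{V}{\na f}\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $\ip{\na a(s)}{J_u}=a\theta(|He|^2-\Delta u\,H(e,e))$. So \eqref{B} with the weight $a(s)$ reads
$$\int a(|H|^2-\theta|He|^2)\le\int(f\Delta u+as^2).$$
Since $a(1-\theta)=(sa)'\ge a_0$, this gives the first inequality in \eqref{w22}. The second follows from $a(\Delta u)^2=f\Delta u+a\theta H(e,e)\Delta u$.

Next use \eqref{B} with the weight $a^2\phi$. As $a^2J_u=fV-a^2sA\na s$, it becomes
$$\int\phi\Big(a^2\big(|H|^2-2\theta|He|^2+\theta^2H(e,e)^2\big)-f^2-|V|^2\Big)\le\int\ip{fV-a^2sA\na s}{\na\phi}.$$
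The inner bracket equals $|A^{1/2}HA^{1/2}|^2\ge0$. Moreover
$$\int(\phi f^2+f\ip V{\na\phi})=\int f\dv(\phi V)=-\int\phi\ip V{\na f},$$
and \eqref{jac0} follows.
\end{proof}

For a Lipschitz function $h$ we write from now on
$$W=\sqrt{1+|\na h|^2},\qquad\Theta=1/W,\qquad V=V(h)=\na h/W,\qquad A=I-V\otimes V,\qquad f=\dv V .$$
This agrees with the notation above when $L>\Lip h$. Note that $\Theta^2I\le A\le I$ and $A\na h=\Theta V$. We call $h$ \emph{regular} if it is Lipschitz, $h\in D(\Delta)$ and $f\in W^{1,2}$.

The next proof combines Galerkin approximation with the Bochner inequality, as Schulz--Violo \cite{SV} do for quasilinear equations.

\begin{proposition}\label{exist}
Let $b,b_0$ be bounded Lipschitz functions such that $b\ge c>0$, $|b_0|\le4b$, and $b_0$ has bounded support. Then there is a regular $h$ with $|h|\le4$ and $\dv V(h)=bh+b_0$.
\end{proposition}
\begin{proof}
Let $C_1=4\Lip b+\Lip b_0$ and $L=2(1+C_1)/c$. Choose an admissible $a$ equal to $(1+s^2)^{-1/2}$ on $[0,L]$, and let $\Psi(s)=\int_0^sta(t)dt$. The functional
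$$u\mapsto\int\big(\Psi(|\na u|)+\tfrac12bu^2+b_0u\big)$$
is convex, continuous and coercive on $W^{1,2}$. Let $u_i$ minimize it on the spectral subspace of $-\Delta$ for the interval $[0,i]$. These subspaces have dense union, so $(u_i)$ is a minimizing sequence, bounded in $W^{1,2}$. They are invariant under $\Delta$, so we may vary $u_i$ in the direction $\Delta u_i$:
$$\int\dv\big(a(|\na u_i|)\na u_i\big)\Delta u_i=\int(bu_i+b_0)\Delta u_i\le \mathrm{const}\cdot\|\Delta u_i\|_{L^2}.$$
By \eqref{w22}, $(u_i)$ is bounded in $D(\Delta)$. A weak limit $h\in D(\Delta)$ minimizes the functional on $W^{1,2}$, so $\dv(a(|\na h|)\na h)=bh+b_0\in W^{1,2}$. Testing with $(h-4)_+$ and $(-h-4)_+$ gives $|h|\le4$.

Apply \eqref{jac0} to $u=h$ and $\phi=\gamma(s^2)$, where $\gamma$ is nondecreasing and vanishes exactly on $[0,L^2]$. The left side is nonnegative, so
$$0\le\int\phi\,as\,(as+C_1-cs).$$
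For $s>L$ we have $a\le1/L\le c/2$, and the last factor is negative. Hence $|\na h|\le L$. So $h$ is Lipschitz and $a(|\na h|)\na h=V(h)$.
\end{proof}

Let $h$ be regular. The Dirichlet form and the Laplacian of its graph are
$$\cE(u,\phi)=\int W\ip{A\na u}{\na\phi},\qquad \cL u=W^{-1}\dv(WA\na u).$$
We have $WA\na v=W\na v-\ip{\na h}{\na v}V$ and $\na W=\Hess h\,V$. So the Leibniz rule gives, for Lipschitz $v\in D(\Delta)$,
\begin{equation}\label{L}
\cL v=\Delta v-\Hess v(V,V)-f\ip V{\na v},\qquad \cL h=\Theta f,\qquad \cL(h^2)=2h\Theta f+2|V|^2 .
\end{equation}

Let $\Omega$ be a bounded Borel set, $u\in W^{1,2}_{loc}$ and $F\in L^1(\Omega)$. We say that $\cL u\ge F$ \emph{on} $\Omega$ if $-\cE(u,\phi)\ge\int WF\phi$ for every nonnegative $\phi\in W^{1,2}\cap L^\infty$ vanishing outside $\Omega$. We define $\cL u\le F$ likewise. When $F\in L^2(\Omega)$, truncation shows that unbounded $\phi$ are allowed too.

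We call $h$ \emph{almost minimal on} $\Omega$ if $|f|\le1$ and $\ip{\na f}{\na h}\ge0$ on $\Omega$. This property is preserved when $h$ is replaced by $-h$, and when $(d,h)$ is replaced by $(d/r,h/r)$ with $r\le1$. Since $W^{-2}s\na s=-W\na\Theta$, inequality \eqref{jac0} shows that it implies the Jacobi inequality
\begin{equation}\label{jac}
\cL\Theta\le\Theta\qquad\text{on }\Omega .
\end{equation}

The next lemma turns a cut-off function into a supersolution. Its estimate does not involve the slope of $h$.

\begin{lemma}\label{corr}
Let $h$ be regular and almost minimal on a bounded Borel set $\Omega$, and let $\eta\in D(\Delta)$ be nonnegative and Lipschitz. There is $\omega\in W^{1,2}$ with $\omega\ge\eta$, $\cL\omega\le2\omega$ on $\Omega$, and $\int\omega\le[\eta]$.
\end{lemma}
\begin{proof}
Let $\mathcal V\subset W^{1,2}$ be the closed subspace of functions vanishing outside $\Omega$. Since $W$ is bounded, there is $z\in\mathcal V$ with
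$$\cE(z,\phi)+2\int Wz\phi=\int W|\cL\eta|\phi\qquad\text{for all }\phi\in\mathcal V .$$
Testing with $(-z)_+$ gives $z\ge0$. So $\omega=\eta+z$ satisfies $\omega\ge\eta$ and $\cL\omega\le2z\le2\omega$ on $\Omega$.

Now take $\phi=\Theta z_t$, where $z_t=\min\{z/t,1\}$. Dropping the term $\int\ip{A\na z}{\na z_t}\ge0$ and letting $t\to0$, we get
$$\cE(z,\Theta)+2\int z\le\int_\Omega|\cL\eta| .$$
By \eqref{jac}, $\cE(z,\Theta)\ge-\int z$. Hence $\int z\le\int_\Omega|\cL\eta|$, and \eqref{L} gives $\int\omega\le[\eta]$.
\end{proof}

\section{A local maximum principle on graphs}

Fix $p\in Z$.

\begin{proposition}\label{lmp}
For $\delta\in(0,1)$ there are $\epsilon_0(N,\delta)\in(0,1)$ and $\Lambda_0(N,\delta)\ge1$ with the following property. Let $h$ be regular, let $\psi\in W^{1,2}_{loc}$ satisfy $\psi\le1$ on $B_5$, and put $\Omega=B_5\cap\{\psi>0\}$. Suppose that for a constant $\Lambda\ge-1$
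\begin{equation}\label{sub}
|f|\le1\quad\text{and}\quad\cL\psi\ge\Lambda-|\na\psi|\qquad\text{on }\Omega .
\end{equation}
If either {\rm(i)} $\capa(\Omega\cap B_2)\le\epsilon_0\m(B_1)$ or {\rm(ii)} $\Lambda\ge\Lambda_0$, then $\psi\le\delta$ on $B_1$.
\end{proposition}

We normalize $\m(B_1)=1$, and first study a penalized obstacle problem. Fix $\lambda\ge1$, $\alpha\ge0$ and $r\in[1,5]$. For $j\in\mathbb N$ let $v_j$ minimize
$$\int(|\na v|^2+\lambda v^2)+j\int_{B_r}W(\psi-\alpha-v)_+^2$$
on $W^{1,2}$. By truncation $0\le v_j\le1$. Put $w_j=(\psi-\alpha-v_j)_+$ and $g_j=jWw_j\mathbf 1_{B_r}$. Then
\begin{equation}\label{el}
\Delta v_j=\lambda v_j-g_j .
\end{equation}
The function $g_j\ge0$ is bounded and vanishes outside $B_r\cap\{\psi>\alpha\}\subset\Omega$. In particular, $v_j$ is Lipschitz by (b).

Let $v_\infty$ minimize $\int(|\na v|^2+\lambda v^2)$ under the constraint $v\ge\psi-\alpha$ on $B_r$. Its energy bounds all the penalized minima. So every weak limit point of $(v_j)$ satisfies the constraint and equals $v_\infty$. Lower semicontinuity then gives
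\begin{equation}\label{pen}
v_j\to v_\infty\ \text{ in }W^{1,2},\qquad j\int_{B_r}Ww_j^2\to0 .
\end{equation}
Below we drop the index $j$, and $o(1)$ refers to $j\to\infty$ with all other data fixed.

\begin{lemma}\label{key}
Assume \eqref{sub}, and put $P=\Hess v+g\,V\otimes V$. Let $0\le\zeta\le1$ be an $\ell$-Lipschitz function vanishing outside $B_r$, where $\ell\ge1$. Then
\begin{align}
\int\zeta g|\na v|&\le\int\zeta|P||\na v|+2\lambda\ell\|v\|^2,\label{k1}\\
\int\zeta^2|P|^2+4\Lambda\int\zeta^2g&\le C\lambda^2\ell^2\|v\|^2+o(1).\label{k2}
\end{align}
\end{lemma}
\begin{proof}
Write $H=\Hess v$. As $H\le P$ in the sense of quadratic forms, \eqref{el} gives
$$\dv(|\na v|\na v)\le|\na v|(\lambda v-g+|P|).$$
Integrating against $\zeta$ proves \eqref{k1}.

Since $|V|\le1$, we have $|H|^2\ge|P|^2-2gH(V,V)-g^2$. By \eqref{el}, $g^2+(\Delta v)^2=\lambda^2v^2-2g\Delta v$. Using \eqref{L} and $|f|\le1$ on $\{g>0\}$, we obtain
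\begin{equation}\label{pt}
|H|^2-(\Delta v)^2\ge|P|^2+2g\cL v-2g|\na v|-\lambda^2v^2 .
\end{equation}
Also $J_v=\lambda v\na v-P\na v-gA\na v$, so
\begin{equation}\label{J}
|J_v|\le(\lambda v+|P|+g)|\na v| .
\end{equation}

The function $\phi=j\zeta^2w$ can be used in \eqref{sub}, and $W\phi=\zeta^2g$. We have $\na v=\na\psi-\na w$ on $\{w>0\}$, and $\na\phi=0$ on $\{w=0\}$. Therefore
\begin{align*}
\int\zeta^2g\cL v&=-\cE(\psi,\phi)+\cE(w,\phi)\\
&\ge\int\zeta^2g(\Lambda-|\na v|)+j\int W\big(\Theta^2\zeta^2|\na w|^2-3\ell\zeta w|\na w|\big).
\end{align*}
The last term is at least $-\frac94\ell^2j\int_{B_r}W^3w^2$. This is $o(1)$ by \eqref{pen}, since $W$ is bounded. Inserting this estimate, \eqref{pt} and \eqref{J} into \eqref{B} with the weight $\zeta^2$, we get
$$\int\zeta^2|P|^2+2\Lambda\int\zeta^2g\le C\lambda^2\ell\|v\|^2+2\ell\int\zeta|P||\na v|+6\ell\int\zeta g|\na v|+o(1).$$
Now \eqref{k2} follows from \eqref{k1} and $8\ell\zeta|P||\na v|\le\frac12\zeta^2|P|^2+32\ell^2|\na v|^2$.
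\end{proof}

\begin{proof}[Proof of Proposition \ref{lmp}]
(i) We may take $\Lambda=-1$. We run a De Giorgi iteration on
$$y(\alpha,r)=\capa(B_r\cap\{\psi>\alpha\}).$$
Let $0\le\alpha<\alpha'$ and $1\le r'<r\le2$, and put $y=y(\alpha,r)\le1$. We claim that
\begin{equation}\label{dg}
y(\alpha',r')\le C(\alpha'-\alpha)^{-2}(r-r')^{-3}\,y^{1+\frac1{2N}} .
\end{equation}
We may assume $y>0$. Take $\lambda=1$. Any competitor $u$ in the definition of $y$ satisfies $u\ge\psi-\alpha$ on $B_r$, so $\|v\|\le\|u\|$. By \eqref{el}, also $\int g\le\int gu\le\|v\|\|u\|$. Hence
$$\|v\|^2\le y,\qquad \int g\le y .$$
Put $Q=|\na v|^2+v^2$. Testing \eqref{el} with $\min\{v,\sqrt y\}$ gives
\begin{equation}\label{split}
\int_{\{v<\sqrt y\}}Q\le y^{3/2},\qquad\m(\{v\ge\sqrt y\})\le y^{1/2}.
\end{equation}

Let $r''=(r+r')/2$ and $\ell=2/(r-r')$, and take $\zeta=1$ on $B_{r''}$ in Lemma \ref{key}. By \eqref{k2}, $\int\zeta^2|P|^2\le C\ell^2y+o(1)$. Since $|\na Q|\le2(|P|+g+v)|\na v|$, it follows from \eqref{k1} and \eqref{sob} that
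$$\|\zeta Q\|_{L^{N/(N-1)}}\le C\int\big(|\na(\zeta Q)|+\zeta Q\big)\le C\ell y+o(1).$$
We combine this with \eqref{split} by H\"older's inequality and let $j\to\infty$:
$$\int_{B_{r''}}(|\na v_\infty|^2+v_\infty^2)\le C\ell\,y^{1+\frac1{2N}} .$$
On $B_{r'}\cap\{\psi>\alpha'\}$ we have $v_\infty\ge\alpha'-\alpha$. Let $0\le\xi\le1$ be $\ell$-Lipschitz, equal to $1$ on $B_{r'}$ and to $0$ outside $B_{r''}$. The competitor $\xi v_\infty/(\alpha'-\alpha)$ proves \eqref{dg}.

The numbers $y_i=y(\delta-2^{-i}\delta,\,1+2^{-i})$ thus satisfy $y_0\le\epsilon_0$ and $y_{i+1}\le C\delta^{-2}32^iy_i^{1+1/(2N)}$. If $\epsilon_0$ is small in terms of $N$ and $\delta$, then $y_i\to0$. So $\m(B_1\cap\{\psi>\delta\})=0$.

(ii) Take $\alpha=0$, $r=5$ and $\lambda=\Lambda^{1/4}$. Comparison with a cut-off function equal to $1$ on $B_5$ gives $\|v\|^2\le C\lambda$. So \eqref{k2} yields $\int_{B_4}g\le C/\lambda+o(1)$. Let $0\le\xi\le1$ be $1$-Lipschitz and vanish outside $B_4$. Testing \eqref{el} with $\xi^2v$ and letting $j\to\infty$, we get
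$$\int\big(|\na(\xi v_\infty)|^2+\lambda\xi^2v_\infty^2\big)\le C/\lambda+\int v_\infty^2|\na\xi|^2 .$$
Choosing $\xi=1$ on $B_3$ gives $\int_{B_3}v_\infty^2\le C/\lambda$. Choosing next $\xi=1$ on $B_2$ and $\xi=0$ outside $B_3$ gives $\|\xi v_\infty\|^2\le C/\lambda$. Hence
$$\capa(B_2\cap\{\psi>\delta/2\})\le C\delta^{-2}\Lambda^{-1/4}.$$
If $\Lambda_0$ is large, case (i) applies to $\psi-\delta/2$, with $\delta/2$ in place of $\delta$.
\end{proof}

The auxiliary function in the next lemma is modelled on Korevaar's \cite{Ko}. Proposition \ref{lmp} takes the place of the Hessian bound for the distance function which his argument needs.

\begin{lemma}\label{kor}
Let $T\ge1$. Let $h$ be regular, with $h\ge-4T$ on $B_5$, and almost minimal on $B_5\cap\{h<2T\}$. Then $W\le e^{CT^2}$ on $B_1\cap\{h\le T\}$.
\end{lemma}
\begin{proof}
Let $\Lambda_0=\Lambda_0(N,\frac1{12})$, $\mu=72T^2(\Lambda_0+2)$ and $\epsilon=e^{-\mu}/\mu$. Put
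$$q=\log(1+\Theta/\epsilon),\qquad\psi=\frac{2T-h}{6T}-\frac q\mu .$$
Then $\psi\le1$ on $B_5$. On $\Omega=B_5\cap\{\psi>0\}$ we have $h<2T$ and $q<\mu$, so $\Theta\le1/\mu$. Testing \eqref{jac} with $\phi/(\epsilon+\Theta)$ shows that $\cL q\le1-\ip{A\na q}{\na q}$ on $\Omega$. From $\na q=-\mu(\na\psi+\na h/(6T))$ and $A\na h=\Theta V$ we get, on $\Omega$,
$$\frac1\mu\ip{A\na q}{\na q}\ge\frac{\mu(1-\Theta^2)}{36T^2}-\frac{\mu\Theta}{3T}|\na\psi|\ge\Lambda_0+2-|\na\psi| .$$
As $|\cL h|\le1$ there, $\cL\psi\ge\Lambda_0-|\na\psi|$ on $\Omega$. Proposition \ref{lmp}(ii) gives $\psi\le\frac1{12}$ on $B_1$. Where also $h\le T$, this means $q\ge\mu/12\ge1$, and so $\Theta\ge\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
Rescale so that $R=1$. Let $h$ be the product of $u$ with a smooth function that has compact support in $B_6$ and equals $1$ on $B_5$. Then $h$ is regular and $f=0$ on $B_5$. Apply Lemma \ref{kor} with $T=1+u(p)$.
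\end{proof}

\section{Separation of weakly minimal sets}

Weak minimality enters the proof of Theorem \ref{main} only through the next lemma. Its logarithmic barriers are the classical ones for mean convex domains \cite{JS}.

\begin{lemma}\label{sep}
Let $M_1,M_2$ be disjoint and weakly minimal in an open set $G$. Let $D\subset G$ be a compact set meeting both, and let $\tau_0>0$. Then there is a regular $h$ with $|h|\le4$, $h<-2$ on $M_1\cap D$ and $h>2$ on $M_2\cap D$, which is almost minimal on
$$D\setminus\Big(\big(\{h<-2\}\cap B_{\tau_0}(M_1)\big)\cup\big(\{h>2\}\cap B_{\tau_0}(M_2)\big)\Big).$$
\end{lemma}
\begin{proof}
Choose $t_1>0$ with $\{\rho_D\le2t_1\}\subset G$. Put $G_1=B_{t_1}(D)$, $E_i=M_i\cap\{\rho_D\le2t_1\}$ and $\rho_i=\rho_{E_i}$. The sets $E_1,E_2$ are compact and disjoint, and $\rho_i=\rho_{M_i}$ on $G_1\cap\{\rho_i<t_1\}$. Cover $E_i$ by finitely many balls as in \eqref{wm}. This gives $C_0$ such that, for all small $\tau>0$,
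\begin{equation}\label{C0}
\Delta\rho_i\le C_0\rho_i\qquad\text{on }G_1\cap\{0<\rho_i<2\tau\}.
\end{equation}
Fix such a $\tau$ with $3\tau<\tau_0$, $6\tau<d(E_1,E_2)$ and $5\tau^2C_0<1$.

Let $\varphi(t)=4+\tau\log(t/\tau)$ for $t\ge t_0$, where $t_0\in(0,\tau)$ is defined by $\varphi(t_0)=-\frac52$. Extend $\varphi$ to a smooth nondecreasing function on $[0,\infty)$ which equals $-3$ near $0$. Put $\bar h_i=\varphi(\rho_i)$ and $\sigma=\varphi'/\sqrt{1+\varphi'^2}$. By (c), $V(\bar h_i)=\sigma(\rho_i)\na\rho_i$. For $t\in[t_0,2\tau]$ we have $\sigma=\tau/\sqrt{\tau^2+t^2}$, and hence
$$\sigma'+C_0t\sigma=-t\sigma\Big(\frac1{\tau^2+t^2}-C_0\Big)\le-4c$$
for some constant $c\in(0,\frac14]$. By \eqref{C0}, $\dv V(\bar h_i)\le-4c$ on $G_1\cap\{t_0<\rho_i<2\tau\}$. Since $\sigma$ vanishes near $0$, (c) also gives a constant $\beta\ge1$ with $\dv V(\bar h_i)\le\beta-1$ on $\{\rho_i<2\tau\}$.

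The compact set $\{\rho_i\le t_0\}\cup(\{\rho_i\le2\tau\}\setminus G_1)$ is disjoint from the closed set $\{\rho_i\ge3\tau\}\cup(D\cap\{\bar h_i\ge-2\})$. Choose a Lipschitz function $0\le\chi_i\le1$ equal to $1$ near the first set and to $0$ on the second. Then
\begin{equation}\label{bar}
\dv V(\bar h_i)\le-4c+\beta\chi_i\qquad\text{on }\{\rho_i<2\tau\}.
\end{equation}
Proposition \ref{exist} gives a regular $h$ with $|h|\le4$ and
$$\dv V(h)=F(\cdot,h),\qquad F(x,t)=ct+\beta\chi_1(x)(t+4)+\beta\chi_2(x)(t-4).$$

On $\{\rho_1<2\tau\}$ we have $\chi_2=0$ and $\bar h_1\ge-3$, so $\dv V(\bar h_1)\le F(\cdot,\bar h_1)$ there by \eqref{bar}. The Lipschitz function $w=(h-\bar h_1)_+$ is supported in $\{\rho_1\le\tau\}$, because $\varphi(\tau)=4$. Therefore
$$\int\ip{V(h)-V(\bar h_1)}{\na w}+\int\big(F(\cdot,h)-F(\cdot,\bar h_1)\big)w\le0 .$$
The first integrand is nonnegative, and the second is at least $cw^2$. So $h\le\bar h_1$, and symmetrically $h\ge-\bar h_2$.

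In particular, $h\le-3$ on $E_1$ and $h\ge3$ on $E_2$. At a point of $D$ where $\chi_1>0$ we have $h<-2$ and $\rho_{M_1}<\tau_0$. At a point of $D$ where $\chi_2>0$ we have $h>2$ and $\rho_{M_2}<\tau_0$. On the rest of $D$ we have $f=ch$. There $|f|\le1$, and $\na f=c\na h$ by (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $p\in\overline{M_1}\cap\overline{M_2}\cap U$. Then $p\in S$. After enlarging the distance we may assume $\overline{B_7}\subset U$, where $B_r=B_r(p)$. Put $S_0=S\cap\overline{B_7}$.

Let $\eta_j$ be given by Lemma \ref{null} with $\sigma=1/j$, and let $O_j\subset B_{1/j}(S_0)$ be an open neighborhood of $S_0$ on which $\eta_j\ge1$. Each compact subset of $\overline{B_7}\setminus S$ lies in $D_j=\overline{B_7}\setminus O_j$ for large $j$. For large $j$, let $h_j$ be given by Lemma \ref{sep} with $G=U\setminus S$, $D=D_j$ and $\tau_0=1/j$. We write $W_j,\Theta_j,\cL_j$ for the associated objects.

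\emph{Step 1: the slope away from $S$.} Let $x\in B_7\setminus S$. Choose $r\le1$ so that $B_{6r}(x)\subset B_7\setminus S$ misses one of $M_1,M_2$. Suppose it misses $M_1$. Then for large $j$ the function $h_j$ is almost minimal on $B_{5r}(x)\cap\{h_j<2\}$. Lemma \ref{kor}, applied to $(d/r,h_j/r)$ with $T=1/r$, gives $W_j\le e^{C_N/r^2}$ on $B_r(x)\cap\{h_j\le1\}$. If the ball misses $M_2$, we argue with $-h_j$. So for each compact $E\subset B_7\setminus S$ there is $C_E\ge1$ such that, for large $j$,
\begin{equation}\label{away}
W_j\le C_E\qquad\text{on }E\cap\{|h_j|\le1\}.
\end{equation}

\emph{Step 2: the slope near $S$.} By Lemma \ref{null}, we can fix an open set $O\supset S_0$ with $\capa(O)\le\epsilon_0(N,\frac1{28})\m(B_1)$. Let $\Gamma=C_E$ for $E=\overline{B_5}\setminus O$. The function $h_j$ is almost minimal on
$$\Omega_j=B_5\cap\{\eta_j<1\}\cap\{|h_j|<1\}.$$
Lemma \ref{corr} gives $\omega_j\ge\eta_j$ with $\cL_j\omega_j\le2\omega_j$ on $\Omega_j$ and $\int\omega_j\le1/j$. Put
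$$\psi_j=\tfrac17\big(1-h_j^2-\Gamma\Theta_j-\omega_j\big).$$
On $B_5\cap\{\psi_j>0\}$ we have $|h_j|<1$, $\eta_j\le\omega_j<1$ and $W_j>\Gamma$. So this set lies in $\Omega_j$, and by \eqref{away} it lies in $O$ for large $j$. On it, by \eqref{L} and \eqref{jac},
$$\cL_j(h_j^2)\le4,\qquad\cL_j(\Gamma\Theta_j)\le1,\qquad\cL_j\omega_j\le2,$$
and hence $\cL_j\psi_j\ge-1$. Proposition \ref{lmp}(i) gives $\psi_j\le\frac1{28}$ on $B_1$. Consequently
\begin{equation}\label{near}
W_j\le4\Gamma\quad\text{on }B_1\cap\{|h_j|\le\tfrac12\}\cap\{\omega_j\le\tfrac14\},\qquad\m(\{\omega_j>\tfrac14\})\le4/j .
\end{equation}

\emph{Step 3: the limit.} Let $u_j=\max\{-\frac12,\min\{h_j,\frac12\}\}$. By \eqref{away} and (b), applied after multiplying by cut-off functions, the $u_j$ are locally uniformly Lipschitz on $B_1\setminus S$. A subsequence converges there, locally uniformly and weakly in $W^{1,2}_{loc}$, to a locally Lipschitz function $u$. We have $u=-\frac12$ on $M_1\cap B_1$ and $u=\frac12$ on $M_2\cap B_1$. For compact $E\subset B_1\setminus S$ and large $j$, \eqref{away} and \eqref{near} give
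$$\int_E(|\na u_j|-4\Gamma)_+\le4C_E/j .$$
The left side is convex in $\na u_j$, so $|\na u|\le4\Gamma$ on $B_1\setminus S$.

Let $\zeta$ be a Lipschitz function with compact support in $B_1$ and $\zeta=1$ on $B_{1/2}$. By Lemma \ref{null}, the Lipschitz functions $(1-\min\{\eta_j,1\})\zeta u$ converge in $W^{1,2}$. Their limit $\zeta u$ has bounded gradient, so it has a Lipschitz representative on $Z$. By continuity, this representative equals $u$ at every point of $B_{1/2}\setminus S$. It therefore takes both values $\pm\frac12$ arbitrarily close to $p$, which is impossible.
\end{proof}

\section{Connectedness and limiting cones}

Weak minimality is a local property. If $M$ is weakly minimal in $U$, $U'\subset U$ is open, and $M'$ is open and closed in $M\cap U'$, then $M'$ is weakly minimal in $U'$. Indeed, $\rho_{M'}=\rho_M$ near each point of $M'$.

\begin{lemma}\label{dense}
Let $M$ be weakly minimal in $U$, and let $S\subset U$ be relatively closed with $\cH^{-2}(S)=0$. Then $M\setminus S$ is dense in $M$.
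\end{lemma}
\begin{proof}
Otherwise there are $x\in M$ and a ball $B=B_r(x)$ as in \eqref{wm} with $\overline B\subset U$ and $M\cap B\subset S$. Apply Lemma \ref{null} to $S\cap\overline B$, and multiply test functions by $1-\min\{\eta,1\}$. In the limit we find that $\Delta\rho_M\le C\rho_M$ on all of $B$. Also $|\na\rho_M|=1$ a.e.\ on $B$.

Let $0\le\zeta\le1$ be Lipschitz, compactly supported in $B$, and equal to $1$ near $x$. For $t\le1$ and an integer $i\ge2$, testing with $\zeta^i(t-\rho_M)_+$ gives
$$\int_{\{\rho_M<t\}}\zeta^i\le C_i\,t\int_{\{\rho_M<t\}}\zeta^{i-1},$$
where $C_i$ does not depend on $t$. Hence $\m(B_t(x))=O(t^i)$ as $t\to0$, for every $i$. This contradicts the Bishop--Gromov inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smp}]
(i) Suppose that $S=M_1\cap M_2\cap U'$ is $\cH^{-2}$-null, where $U'=U\cap B_r(x)$. The sets $(M_i\cap U')\setminus S$ are disjoint and weakly minimal in $U'\setminus S$. By Lemma \ref{dense}, $x$ lies in the closure of both. This contradicts Theorem \ref{main}.

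(ii) Suppose that $M\setminus S$ is the disjoint union of nonempty relatively closed sets $M_1,M_2$. Both are weakly minimal in $U\setminus S$. Their closures in $U$ cover $M$ by Lemma \ref{dense}, and are disjoint by Theorem \ref{main}. So $M$ is not connected.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
The limit $Z$ is an $\RCD(-n\kappa^2,n+1)$ space. Fix $R>0$. For large $i$, the Heintze--Karcher comparison gives
$$\Delta\rho_{M_i}\le n\kappa\tanh(\kappa\rho_{M_i})\le n\kappa^2\rho_{M_i}\qquad\text{on }B_R(p_i)\setminus M_i$$
in the distribution sense (see \cite[\S5]{D1}). It is known that such a bound passes to the limit without \eqref{vol} (cf.\ \cite[\S5]{Ke}), and we recall why. The $1$-Lipschitz functions $\rho_{M_i}$ converge to $\rho_{M_\infty}$ locally uniformly, hence locally weakly in $W^{1,2}$. A nonnegative Lipschitz $\phi$ with compact support in $Z\setminus M_\infty$ is a strong $W^{1,2}$ limit of nonnegative Lipschitz functions $\phi_i$ with uniformly bounded supports disjoint from $M_i$. The pairings $\int\ip{\na\rho_{M_i}}{\na\phi_i}$ then converge \cite{AH}. So $M_\infty$ is weakly minimal in $Z$.

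In the conical case, let $S'\subset X$ be closed with $\cH^{k-2}(S')=0$, and put $S=(\{o\}\cup CS')\times\R^{n-k}$. Away from the spine, $S$ is locally bi-Lipschitz to $S'\times\R^{n-k+1}$, and the spine has dimension $n-k\le n-2$. Hence $\cH^{n-1}(S)=0$. By non-collapsing, $\m(B_r(x))\le\mathrm{const}\cdot r^{n+1}$ for $r\le1$, so $\cH^{-2}(S)=0$.

The cone $M_\infty$ is connected, so $M_\infty\setminus S$ is connected by Theorem \ref{smp}(ii). This set is homeomorphic to $(Y\setminus S')\times(0,\infty)\times\R^{n-k}$, and therefore $Y\setminus S'$ is connected. Finally, if $S'=Y_1\cap Y_2$ were $\cH^{k-2}$-null, the two cones would meet exactly in the nonempty null set $S$. Theorem \ref{smp}(i) excludes this.
\end{proof}

\end{document}
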